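\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\prf}{\noindent{\bf Proof.\ }}
\newcommand{\prfe}{\hspace*{\fill}$\Box$\medskip}

\title{A power rate for the Lyapunov functional of the three-dimensional
Vlasov-Poisson and Euler-Poisson systems, and improved dispersion estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the repulsive Vlasov-Poisson and pressureless Euler-Poisson systems in
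$\R^3$ we prove that the Lyapunov functional of Dolbeault and Rein approaches
its limit at a rate $t^{-\delta}$, where $\delta>0$ is universal. No smallness
or symmetry is assumed. The kinetic energy relative to the expansion is
$O(t^{-1-\delta})$, which improves the estimate of Illner-Rein and Perthame by
a power of time. For the Vlasov-Poisson system we also obtain a space-time
$L^2$ estimate for the density, the decay $t^{-1/2}$ of the field in
$L^\infty$, and uniform convergence of the velocities at the rate $t^{-1/36}$.
\end{abstract}

\noindent{\bf Mathematics Subject Classification.} 35B40, 35Q83, 82C40.

\section{Introduction}

We are interested in the plasma physics case of the Vlasov-Poisson system (VP)
\[
\partial_tf+v\cdot\partial_xf-\partial_xU\cdot\partial_vf=0,\qquad
-\Delta U=\rho=\int f\,dv,
\]
and of the pressureless Euler-Poisson system (EP)
\[
\partial_t\rho+\dv(\rho u)=0,\qquad
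\partial_tu+(u\cdot\partial_x)u=-\partial_xU,\qquad-\Delta U=\rho .
\]
The space dimension is three, $U$ vanishes at infinity, and the data are
prescribed at $t=1$. A solution of (VP) will be the global classical solution
\cite{LP,Pf,Sc} with nonnegative data in $C^1_c(\R^6)$. A solution of (EP) will
be a global $C^1$ solution whose density is nonnegative and compactly
supported, locally uniformly in time; $f$ then stands for the measure
$\rho\,\delta_{v=u}$. For both systems
\begin{equation}\label{L}
K(t)=t\iint\Bigl|v-\frac xt\Bigr|^2f\,dv\,dx,\qquad
L(t)=K(t)+t\int|\partial_xU|^2dx
\end{equation}
satisfy $dL/dt=-K/t$. Our main result is that, with universal constants
$\delta>0$ and $C$,
\begin{equation}\label{intro}
K(t)+L(t)-L(\infty)\le C\,L(1)\,t^{-\delta},\qquad t\ge1 .
\end{equation}

The difficulty is that the potential part of $L$ does not tend to zero, so the
dissipation cannot be compared with $L$. In Section 2 we subtract a smooth
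background potential and obtain a family of almost monotone functionals.
Section 3 shows that, on average in time, little potential energy is stored at
small scales. In Section 4 this is used to improve the background whenever the
dissipation is small, which proves (\ref{intro}). Section 5 contains the
resulting dispersion estimates, among them, for (VP),
\[
\|\rho(t)\|_{5/3}\le Ct^{-\frac35(1+\delta)},\qquad
\int_T^{2T}\!\!\int\rho^2\,dx\,dt\le CT^{-\frac23-\delta}.
\]
In Section 6 we deduce that $|v-x/t|\le Ct^{-1/36}$ on the support of $f$ and
that $\|\partial_xU(t)\|_\infty\le Ct^{-1/2}$.

The identity for $L$, with its consequences $K\le C$ and
$\|\rho\|_{5/3}\le Ct^{-3/5}$, is due to R.~Illner and G.~Rein \cite{IR} and to
B.~Perthame \cite{P}. J.~Dolbeault and G.~Rein \cite[Theorems 4.2 and 4.5]{DR}
derived a refined form of it from a time-dependent rescaling, and observed that
a logarithm is gained along a sequence of times. Optimal rates are known for
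small data \cite{BD,IPWW} and in spherical symmetry \cite{H,Pa}. For general
data the exponents of \cite{IR,P} have, to our knowledge, not been improved.
On the pointwise side, D.~Yang \cite{Y} proved
$\|\partial_xU\|_\infty\le C_\epsilon t^{-1/6+\epsilon}$. Very recently Z.~Wang
\cite{W3} proved that $|v-x/t|\le C(1+\log t)^{-3/2}$ on the support. By
interpolation this gives the rate $t^{-1/3}$ for the field, with a logarithmic
gain.

Our main tool is the compensated integrability of D.~Serre \cite{S1,S2}, who
also applied it to (VP) by means of a positive interaction stress. Its use for
space-time bounds on $\rho$ is found in \cite{W1,Ka}; applied globally in the
variables of Section 2, it gives $T^{-1/2}$ in place of $T^{-2/3-\delta}$
above. Modulated energies for (VP) go back to Y.~Brenier \cite{B}, and the
construction of the background is a variant of Lipschitz truncation \cite{AF}.
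Section 6 follows the method of \cite{W2,W3}, with our space-time estimate as
the new input.

We do not obtain the optimal rate. The exponent $\delta$ given by the proof is
small, while the best one can hope for is $K(t)\le Ct^{-1}\log^2t$ for large
$t$ (Remark~\ref{lower}). That bound, and the decay
$\|\rho\|_\infty\le Ct^{-3}$ for large data, remain open.

\section{Rescaling and modulated Lyapunov functionals}

In Sections 2--4 the constants $c,C>0$ are universal, and $\|\cdot\|$ is the
norm of $L^2(\R^3)$. Let
\[
s=\frac1t\in(0,1],\quad\xi=\frac xt,\quad\eta=x-tv,
\]
\[
F(s,\xi,\eta)=f(t,x,v),\quad\nu(s,\xi)=t^3\rho(t,x),\quad W(s,\xi)=tU(t,x).
\]
Large times correspond to $s\to0$. Phase space volume is preserved, and the
characteristics solve $d\xi/ds=\eta$, $d\eta/ds=-s^{-1}\nabla W$. With
$(\nu,j,\Pi)=\int(1,\eta,\eta\otimes\eta)F\,d\eta$, both systems give
\begin{equation}\label{cons}
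\partial_s\nu+\dv j=0,\qquad\partial_sj+\dv\Pi=-s^{-1}\nu\nabla W,\qquad
-\Delta W=\nu .
\end{equation}
For $a\in\R^3$ and $r,h>0$, the rescaled system is invariant under
\begin{equation}\label{scal}
F\mapsto r^3h^{-2}F(hs,a+r\xi,r\eta/h),\qquad W\mapsto hr^{-2}W(hs,a+r\xi).
\end{equation}
Put $k(s)=\int\tr\Pi\,d\xi$, so that $K=sk$ and $L=sk+\|\nabla W\|^2$. Since
$sk'=-2\int j\cdot\nabla W=-(\|\nabla W\|^2)'$, we have $dL/ds=k$.

If $\phi\in C^1(\R^3)$ and $\nabla\phi\in L^2$, then
$\int\nabla W\cdot\nabla\phi=\int\nu\,(\phi-c_\phi)$, where $c_\phi$ is the
constant such that $\phi-c_\phi\in L^6$. Hence
\begin{equation}\label{dual}
\frac d{ds}\int\nabla W\cdot\nabla\phi\,d\xi=\int j\cdot\nabla\phi\,d\xi .
\end{equation}
For $0<h\le1$ let $\Phi_h$ be the set of $\phi\in C^2(\R^3)$ with
$\nabla\phi\in L^2$ and $|D^2\phi|\le1/h$ in operator norm. We define
\[
N_{h,\phi}(s)=sk(s)+\|\nabla W(s)-\nabla\phi\|^2
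+h\int|\nabla\phi|^2\nu(s)\,d\xi,\qquad
G(h)=\inf_{\phi\in\Phi_h}N_{h,\phi}(h).
\]
The choice $\phi=0$ shows that $G(1)\le L(1)$.

\begin{lemma}\label{mono}
Let $C_0=\exp(8)$, $0<s\le h\le1$ and $\phi\in\Phi_h$. Then
\[
N_{h,\phi}(s)+\frac12\int_s^hk\le C_0N_{h,\phi}(h),\qquad
G(s)+\frac12\int_s^hk\le C_0G(h).
\]
\end{lemma}

\prf Write $N=N_{h,\phi}$ and $b=\int|\nabla\phi|^2\nu$. By (\ref{cons}) and
(\ref{dual}),
\[
N'=k-2\int j\cdot\nabla\phi+2h\int j\cdot D^2\phi\,\nabla\phi
\ge k-4\sqrt{kb}\ge\frac k2-8b\ge\frac k2-\frac8hN .
\]
Multiplying by $\exp(8s/h)$ and integrating gives the first inequality. The
second follows because $\Phi_h\subset\Phi_s$ and $N_{s,\phi}\le N_{h,\phi}$.
\prfe

\section{Local estimates}

We use the following theorem of Serre \cite[Theorem 2.2]{S2}. Let
$A\in L^1(\R^{1+3})$ be a compactly supported field of symmetric positive
semidefinite $4\times4$ matrices whose row-wise divergence is a finite measure.
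Then
\begin{equation}\label{CI}
\int(\det A)^{1/3}\le C\,\|\Div A\|_{\mathcal M}^{4/3},
\end{equation}
where $\|\cdot\|_{\mathcal M}$ is the total mass. Let $D_0$ and $D_1$ be the
masses of the time component and of the space components of $\Div A$. Dilating
time by the factor $D_1/D_0$ turns (\ref{CI}) into
\begin{equation}\label{CI2}
\int(\det A)^{1/3}\le C\,D_0^{1/3}D_1 .
\end{equation}

We need two lower bounds for determinants. The first is taken from \cite{W3}.
If $A=\int(1,\eta)\otimes(1,\eta)\,\omega g\,d\eta$ with $\omega,g\ge0$, then
\begin{equation}\label{det}
\Bigl(\int\omega^{2/3}g\,d\eta\Bigr)^2\le C\|g\|_\infty^{2/3}(\det A)^{1/3}.
\end{equation}
Indeed, $A$ is invertible unless $\omega g=0$ a.e. The function
$q=(1,\eta)\cdot A^{-1}(1,\eta)$ satisfies $\int q\,\omega g\,d\eta=4$ and
$\int q^{-2}d\eta=\pi^2\sqrt{\det A}$, and H\"older's inequality gives
(\ref{det}).

The second concerns the interaction. For a bounded, compactly supported density
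$\mu\ge0$ let $W_\mu=\mu*(4\pi|\cdot|)^{-1}$ and, as in \cite{S2},
\[
S_\mu(\xi)=\frac1{8\pi}\int_0^1\!\!\int\frac{z\otimes z}{|z|^3}\,
\mu(\xi+(1-\alpha)z)\,\mu(\xi-\alpha z)\,dz\,d\alpha\ \ge0 .
\]
Thus each pair of points contributes a positive stress spread over the segment
joining them. Testing against a vector field gives
$\dv S_\mu=\mu\nabla W_\mu$, and $\int\tr S_\mu=\frac12\|\nabla W_\mu\|^2$.
This stress degenerates when $\mu$ is close to a plane, but only in one
direction.

\begin{lemma}\label{two}
Let $B$ be a ball of radius $\lambda$ and $m=\int_B\mu$. The matrix
\[
\Sigma=\iint_{B\times B}\frac{(a-b)\otimes(a-b)}{|a-b|^3}\,\mu(a)\mu(b)\,da\,db
\]
has at least two eigenvalues not smaller than $c\,m^2/\lambda$.
\end{lemma}

\prf For a unit vector $\omega$, the kernel
$(|z|^2-(\omega\cdot z)^2)/|z|^3=\partial_\omega^2|z|$ has Fourier transform
$8\pi(\omega\cdot\kappa)^2/|\kappa|^4\ge0$. Since
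$|\widehat{1_B\mu}(\kappa)|\ge m/2$ for $|\kappa|\le1/\lambda$, Plancherel's
formula gives $\tr\Sigma-\omega\cdot\Sigma\omega\ge c\,m^2/\lambda$. Taking for
$\omega$ an eigenvector of the largest eigenvalue bounds the sum of the other
two from below. \prfe

Now fix $0<h\le1$, $\phi\in\Phi_h$ and $0<\sigma\le h/4$. Put
\[
I=[\sigma,2\sigma],\quad I^*=[\sigma/2,4\sigma],\quad
\av g=\frac1\sigma\int_Ig\,ds,\quad\psi=W-\phi,
\]
\begin{equation}\label{e}
e(\xi)=\frac1\sigma\int_{I^*}
\bigl(h\tr\Pi+|\nabla\psi|^2+h|\nabla\phi|^2\nu\bigr)\,ds .
\end{equation}
Let $\varrho$ be a smooth radial probability density which is positive exactly
on the open unit ball, and $\varrho_\lambda=\lambda^{-3}\varrho(\cdot/\lambda)$.

\begin{prop}\label{local}
Assume that the ball $B=B(a,r)$ satisfies
\begin{equation}\label{good}
\int_{B(a,20r)}e\,d\xi\le(20r)^5h^{-2}.
\end{equation}
Then for $0<\ell\le1$,
\begin{gather}
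\sup_{s\in I}\int_B\nu\le\frac{Cr^3}h,\qquad
\av{\int_B|j|}\le\frac{Cr^4}{h^2},\label{loc1}\\
\av{\int_B|\nabla(\psi-\psi*\varrho_{\ell r})|^2}
\le C\ell^{1/3}\,\frac{r^5}{h^2}.\label{loc2}
\end{gather}
For (VP) we have in addition
\begin{equation}\label{loc3}
\int_I\int_B\nu^2\le C\|f\|_\infty^{2/3}\,r^5h^{-7/3}.
\end{equation}
\end{prop}

\prf By (\ref{scal}), with $\phi$ transformed like $W$, we may assume $a=0$ and
$r=h=1$. Then $\sigma\le1/4$ and $|D^2\phi|\le1$. Write $B_R=B(0,R)$ and
$\beta(s)=1+\|\nabla\psi(s)\|_{L^2(B_{20})}$, so that
$\int_{I^*}\beta^2\le C\sigma$.

\smallskip\noindent{\sl Step 1: the mass.} Testing $\nu=-\Delta\psi-\Delta\phi$
with a cut-off function gives $\int_{B_{19}}\nu\le C\beta$. As
$2|j|\le\nu+\tr\Pi$, we get $\int_{I^*}\int_{B_{19}}(\nu+|j|)\le C\sigma$. The
continuity equation then yields $\int_{B_{18}}\nu\le C$ for every $s\in I^*$.
This proves (\ref{loc1}).

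\smallskip\noindent{\sl Step 2: a localized tensor.} Let
$\zeta\in C_c^\infty(B_{18})$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{17}$.
Set
\[
\mu=\zeta\nu=-\dv(\zeta\nabla\psi)+\nabla\zeta\cdot\nabla\psi-\zeta\Delta\phi .
\]
By Sobolev's inequality $\|\nabla W_\mu\|\le C\beta$. The function
$W-W_\mu=\phi+\psi-W_\mu$ is harmonic in $B_{17}$, so on $B_{16}$ it equals its
convolution with $\varrho$. Therefore
\begin{equation}\label{far}
|\nabla(W-W_\mu)|\le|\nabla\phi|+C\beta,\qquad|D^2(W-W_\mu)|\le C\beta
\qquad\text{on }B_{16}.
\end{equation}
In $B_{17}$ the positive semidefinite tensor
\[
A=\begin{pmatrix}\nu&j^{T}\\ j&\Pi+s^{-1}S_\mu\end{pmatrix}
\quad\text{satisfies}\quad
\Div_{s,\xi}A=\begin{pmatrix}0\\-s^{-1}\nu\nabla(W-W_\mu)\end{pmatrix}.
\]
Choose a cut-off $0\le\chi\le1$ supported in $I^*\times B_{16}$, equal to $1$ on
$I\times B_6$, with $\sigma|\partial_s\chi|+|\nabla\chi|\le C$. Then
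\begin{equation}\label{divA}
\|\Div(\chi A)\|_{\mathcal M}\le\frac C\sigma\int_{I^*}\int_{B_{16}}
\bigl(\tr\Pi+\tr S_\mu+\beta\nu+|\nabla\phi|\nu\bigr)\le C .
\end{equation}
Since $S_\mu\ge0$, (\ref{CI}) and (\ref{det}) with $\omega=1$ give
(\ref{loc3}).

\smallskip\noindent{\sl Step 3: non-concentration.} Let $\mu_1=1_{B_3}\nu$,
$0<\lambda\le1$, and
\[
n=\mu_1*\varrho_\lambda,\qquad X=\av{\int(\lambda n)^{5/2}d\xi}<\infty .
\]
We claim that $X\le C$, and may assume $X>0$. To supply the eigenvalue missing
in Lemma \ref{two} we add an artificial pressure
$p=\lambda(\lambda n)^{5/2}$. From $|\nabla\varrho|\le C\varrho*\varrho$ we get
$\lambda|\nabla n|\le Cn*\varrho_\lambda$. H\"older's and Young's inequalities
then give $\av{\int|\nabla p|}\le CX$. Consider
\[
\tilde A=(\chi A)*\varrho_\lambda*\varrho_\lambda
+\frac{1_I(s)\,p}{sX}\begin{pmatrix}0&0\\0&{\rm Id}\end{pmatrix},
\]
the convolutions being in $\xi$. No time derivative falls on the last term, so
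$\|\Div\tilde A\|_{\mathcal M}\le C$ by (\ref{divA}).

Let $s\in I$ and $\xi\in B_4$. On the convex set $B(\xi,\lambda)$ we have
$\varrho_\lambda*\varrho_\lambda(\xi-\cdot)\ge c\lambda^{-3}$, and the mass of
$\mu$ there is at least $c\lambda^3n(\xi)$. Hence the upper left entry of
$\tilde A$ is at least $cn$. Moreover
$S_\mu*\varrho_\lambda*\varrho_\lambda(\xi)\ge c\lambda^{-3}\Sigma$, with
$\Sigma$ the matrix of Lemma \ref{two} for this ball, so it has two eigenvalues
at least $c(\lambda n)^2$. The Schur complement of the kinetic part of
$\tilde A$ is nonnegative. It follows that
\[
\det\tilde A\ge c\,n\,s^{-3}(\lambda n)^4\,\frac pX
=\frac c{s^3X}(\lambda n)^{15/2}.
\]
As $n$ vanishes outside $B_4$, (\ref{CI}) gives $X^{2/3}\le C$, which is the
claim. Interpolating with $\int n\le C$, we obtain
\begin{equation}\label{nonc}
\av{\|\mu_1*\varrho_\lambda\|^2}\le C\lambda^{-5/3},\qquad0<\lambda\le1 .
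\end{equation}

\smallskip\noindent{\sl Step 4: conclusion.} By (\ref{far}) and Step 1, the
Hessian of
\[
\psi-W_{\mu_1}=(W-W_\mu)-\phi+W_{\mu-\mu_1}
\]
is bounded by $C\beta$ on $B_2$. This part contributes at most $C\ell^2$ to
(\ref{loc2}). Since $\hat\varrho\ge1/2$ on the unit ball, (\ref{nonc}) implies
$\av{\int_{|\kappa|\le2^i}|\hat\mu_1|^2}\le C2^{5i/3}$ for $i\ge0$. Hence
\[
\av{\|\nabla(W_{\mu_1}-W_{\mu_1}*\varrho_\ell)\|^2}
\le C\sum_{i\ge0}\min(1,4^i\ell^2)\,2^{-i/3}\le C\ell^{1/3},
\]
and (\ref{loc2}) follows. \prfe

\section{Decay of the Lyapunov functional}

We keep the notation (\ref{e}) and write $\theta=\sigma/h$. By Lemma
\ref{mono},
\begin{equation}\label{total}
\int e\,d\xi\le CN_{h,\phi}(h)+\frac1\theta\int_{I^*}k .
\end{equation}
The local estimates will be summed over a covering adapted to $e$.

\begin{lemma}\label{cover}
Let $\cA>\int e$. There is a locally finite covering of $\R^3$ by balls
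$B_i=B(a_i,r_i)$ which satisfy (\ref{good}) and
\[
\sum_ir_i^5\le Ch^2\cA .
\]
The balls $3B_i$ have bounded overlap, and $r_{i'}\le2r_i$ if $B_{i'}$ meets
$B_i$. There is a partition of unity $\chi_i\in C_c^\infty(B_i)$ with
$|D^m\chi_i|\le Cr_i^{-m}$ for $m\le2$.
\end{lemma}

\prf Add a Gaussian to $e$ so that the sum $\tilde e$ has integral $\cA$. Call
$B(b,R)$ heavy if $\int_{B(b,R)}\tilde e\ge R^5h^{-2}$. The radii of heavy balls
are bounded, and every point is the center of a heavy ball. Thus
\[
d(a)=\sup\{R-|a-b|:\ B(b,R)\text{ heavy}\}
\]
is positive, bounded and $1$-Lipschitz, and $B(a,2d(a))$ is never heavy. By
Vitali's lemma there are disjoint heavy balls $D_m$, of radii $R_m$, such that
each heavy ball lies in some $5D_m$. Hence $d^2\le25\sum R_m^21_{5D_m}$ and
$\int d^2\le C\sum R_m^5\le Ch^2\cA$.

Next apply Vitali's lemma to the balls $B(a,d(a)/100)$. With $r_i=d(a_i)/10$,
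we obtain disjoint balls $B(a_i,r_i/10)$ such that the $B(a_i,r_i/2)$ cover
$\R^3$. Condition (\ref{good}) holds because $20r_i=2d(a_i)$. On $3B_i$ we have
$7r_i\le d\le13r_i$. This gives the comparison of radii, the bounded overlap,
the local finiteness, and $\sum r_i^5\le C\int d^2$. The $\chi_i$ are obtained
by normalizing bump functions equal to $1$ on $B(a_i,r_i/2)$. \prfe

The next proposition says that $G$ drops whenever the dissipation is small.

\begin{prop}\label{improve}
For every $\epsilon>0$ there is $\theta\in(0,1/8]$, depending only on
$\epsilon$, such that for $0<h\le1$
\[
G(\theta h)\le\epsilon\Bigl(G(h)+\frac1\theta\int_{\theta h/2}^{4\theta h}k\Bigr).
\]
\end{prop}

\prf Let $\phi\in\Phi_h$, $\sigma=\theta h$ and $\cA>\int e$, and take the
covering of Lemma \ref{cover}. For $0<\ell\le1$ define
\[
\cT z=\sum_i\chi_i\,(z*\varrho_{\ell r_i}).
\]
This operator preserves constants, and $\cT z$ on $B_i$ depends only on $z$ on
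$3B_i$. By Poincar\'e's inequality, with $C_\ell$ depending only on $\ell$,
\begin{equation}\label{smooth}
\sup_{B_i}|D^m\cT z|\le C_\ell\,r_i^{-m-1/2}\|\nabla z\|_{L^2(3B_i)},
\qquad m=1,2 .
\end{equation}
In particular $\nabla\cT z\in L^2$ if $\nabla z\in L^2$. Write
$\psi-\cT\psi=\sum\chi_i(\psi-\psi*\varrho_{\ell r_i})$, and use (\ref{loc2})
together with
$\|\psi-\psi*\varrho_{\ell r_i}\|_{L^2(B_i)}\le\ell r_i\|\nabla\psi\|_{L^2(2B_i)}$.
This gives
\begin{equation}\label{approx}
\av{\|\nabla(\psi-\cT\psi)\|^2}\le C\ell^{1/3}h^{-2}\sum_ir_i^5
\le C\ell^{1/3}\cA .
\end{equation}

We next show that $\psi$ varies little on $I$. For $s,s'\in I$ let
$z=\psi(s)-\psi(s')=W(s)-W(s')$. By (\ref{dual}), (\ref{loc1}) and
(\ref{smooth}),
\[
\Bigl|\int\nabla z\cdot\nabla\cT z\Bigr|\le\int_I\int|j|\,|\nabla\cT z|
\le C_\ell\,\theta\sum_i\frac{r_i^{5/2}}h\|\nabla z\|_{L^2(3B_i)}
\le C_\ell\,\theta\cA^{1/2}\|\nabla z\| .
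\]
Hence $\|\nabla z\|\le\|\nabla(z-\cT z)\|+C_\ell\,\theta\cA^{1/2}$. We square,
average over $s$ and $s'$, and use (\ref{approx}):
\begin{equation}\label{slow}
\av{\|\nabla(\psi-\av\psi)\|^2}\le(C\ell^{1/3}+C_\ell\,\theta^2)\cA .
\end{equation}

The new background is $\tilde\phi=\phi+\cT\av\psi$. By (\ref{good}),
$\|\nabla\av\psi\|_{L^2(3B_i)}\le Cr_i^{5/2}/h$. So (\ref{smooth}) gives
$|D^2\tilde\phi|\le C_\ell/h$, and $\tilde\phi\in\Phi_s$ for all $s\in I$ once
$\theta$ is small in terms of $\ell$. It also gives
$|\nabla\cT\av\psi|\le C_\ell r_i/h$ on $B_i$. Together with (\ref{loc1}) and
the definition of $e$, this yields
\[
\av{sk+s\int|\nabla\tilde\phi|^2\nu}\le C_\ell\,\theta\cA .
\]
Finally, $W-\tilde\phi=(\psi-\av\psi)+\av{\psi-\cT\psi}$ is controlled by
(\ref{slow}) and (\ref{approx}). By Lemma \ref{mono},
\[
G(\sigma)\le C_0\av{N_{s,\tilde\phi}(s)}\le(C\ell^{1/3}+C_\ell\,\theta)\cA .
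\]
Let $\cA$ decrease to $\int e$, insert (\ref{total}), and take the infimum over
$\phi$. It remains to choose first $\ell$ and then $\theta$ small. \prfe

\begin{thm}\label{main}
There are universal constants $\delta\in(0,1)$ and $C$ with the following
property. For every solution of (VP) or (EP), the rescaled field
$t^2\partial_xU(t,t\,\cdot)$ has a limit $\nabla W_\infty$ in $L^2(\R^3)$, and
for all $t\ge1$ the quantities (\ref{L}) satisfy
\begin{gather*}
K(t)+\|t^2\partial_xU(t,t\,\cdot)-\nabla W_\infty\|^2\le C\,L(1)\,t^{-\delta},\\
0\le L(t)-\|\nabla W_\infty\|^2\le C\,L(1)\,t^{-\delta}.
\end{gather*}
\end{thm}

\prf Take $\theta$ from Proposition \ref{improve} with $\epsilon=1/(6C_0^2)$,
and fix an integer $m\ge1/\theta$. Let $0<h\le1$. The intervals
$[\theta^{i+1}h/2,4\theta^{i+1}h]$, $0\le i<m$, have disjoint interiors, and
$\int_0^hk\le2C_0G(h)$. For one index $i$ the integral of $k$ over that
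interval is therefore at most $2C_0\theta G(h)$. Proposition \ref{improve} at
$\theta^ih$ and Lemma \ref{mono} give
\[
G(\theta^mh)\le C_0G(\theta^{i+1}h)\le3C_0^2\epsilon\,G(h)=\tfrac12G(h).
\]
We iterate, and use Lemma \ref{mono} for intermediate times. With
$\delta=\log2/(m\log\theta^{-1})$ we find
\begin{equation}\label{Gdecay}
G(h)\le C\,L(1)\,h^\delta,\qquad0<h\le1 .
\end{equation}
Let $h=1/t$. Then $K(t)\le G(h)$ and $L(t)-L(\infty)=\int_0^hk\le2C_0G(h)$. For
$s\le h$ and $\phi\in\Phi_h$, Lemma \ref{mono} gives
$\|\nabla W(s)-\nabla W(h)\|^2\le4C_0N_{h,\phi}(h)$, so the left side is at most
$4C_0G(h)$. Hence $\nabla W(s)$ converges in $L^2$ at the stated rate. Since
$K\to0$, we have $L(\infty)=\|\nabla W_\infty\|^2$. \prfe

\section{Asymptotic behaviour, dispersion}

Let $(X(t),V(t))$ be the characteristics, regarded as elements of $L^2$ with
respect to the initial measure $f(1)$. We have $d\xi/ds=\eta$, $v=\xi-s\eta$ and
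$k(s)\le CL(1)s^{\delta-1}$. Hence $X/t$ and $V$ have a common limit $V_\infty$,
and
\[
\iint\bigl(|X/t-V_\infty|^2+|V-V_\infty|^2\bigr)f(1)\le C\,L(1)\,t^{-1-\delta}.
\]
Passing to the limit in Poisson's equation shows that $-\Delta W_\infty$ is the
image of $f(1)$ under $V_\infty$. Thus $L(\infty)$ is the Coulomb energy
$\|\nabla W_\infty\|^2$ of the distribution of final velocities. We also see
that $\int|x|^2\rho\,dx=O(t^2)$.

The functional of \cite{DR} is
\[
L_R(t)=R\iint\Bigl|v-\frac{\dot R}Rx\Bigr|^2f+R\int U\rho+R^{-2}\int|x|^2\rho,
\]
where, with our origin of time, $\ddot R=R^{-2}$, $R(1)=1$, $\dot R(1)=0$. By
\cite[Theorems 4.2 and 4.5]{DR}, $\dot L_R=-\dot R\iint|v-\dot Rx/R|^2f$. From
$\dot R^2=2-2/R$ we get $\dot R=\sqrt2+O(1/t)$ and
$\dot R/R=1/t+O(t^{-2}\log t)$. Theorem \ref{main} therefore gives:

\begin{cor}
For every solution of (VP) or (EP), as $t\to\infty$,
\[
\iint\Bigl|v-\frac{\dot R}Rx\Bigr|^2f\,dv\,dx=O(t^{-1-\delta}),\qquad
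L_R(t)-L_R(\infty)=O(t^{-\delta}).
\]
\end{cor}

For (VP), the bound on $f$ turns these results into estimates on the density.

\begin{thm}\label{disp}
With a universal constant $C$, every solution of (VP) satisfies, for $t\ge1$ and
$T\ge2$,
\begin{gather}
\|\rho(t)\|_{5/3}\le C\|f\|_\infty^{2/5}L(1)^{3/5}\,t^{-\frac35(1+\delta)},
\nonumber\\
\int_T^{2T}\!\!\int\rho^2\,dx\,dt
\le C\|f\|_\infty^{2/3}L(1)\,T^{-\frac23-\delta}.\label{str}
\end{gather}
\end{thm}

\prf The first estimate follows from Theorem \ref{main} and the usual
interpolation inequality
$\rho^{5/3}\le C\|f\|_\infty^{2/3}\int|v-x/t|^2f\,dv$. For the second take
$\sigma=1/(2T)$ and $h=4\sigma$. By (\ref{total}) and Lemma \ref{mono},
$\int e\le CN_{h,\phi}(h)$. Summing (\ref{loc3}) over the covering of Lemma
\ref{cover} and minimizing over $\phi$ gives
\[
\int_I\int\nu^2\,d\xi\,ds\le C\|f\|_\infty^{2/3}h^{-1/3}G(h).
\]
The left side equals $\int_T^{2T}t\int\rho^2\,dx\,dt$, and (\ref{Gdecay})
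concludes the proof. \prfe

\begin{rem}\label{lower}
Theorem \ref{main} is false with $\delta=1$. For a nonzero solution,
$\int|\xi|^2\nu$ is bounded, so $\|\nabla W\|^2$ is bounded below by a positive
constant. The identity
\[
\frac d{ds}\int\xi\cdot j\,d\xi=k+\frac1{2s}\|\nabla W\|^2
\]
and the Cauchy-Schwarz inequality then give $K(t)\ge c\,t^{-1}\log^2t$ for large
$t$, with $c>0$ depending on the solution.
\end{rem}

\section{Pointwise estimates}

In this section $f$ solves (VP), and the constants in $\lesssim$ depend on
$f(1)$. We write $E=-\partial_xU$, $w=v-x/t$, $m_k=\int|w|^kf\,dv$ and
$M_k=\int m_k\,dx$. Now $I$ denotes $[T,2T]$, with $T\ge2$. On $I$, the
boundedness of $L$, interpolation between $L^1$ and $L^{5/3}$, and (\ref{str})
give
\begin{equation}\label{input}
M_2+\|E\|_2^2\lesssim T^{-1},\quad
\|\rho\|_{3/2}+\|U\|_\infty\lesssim T^{-1/2},\quad
\|\rho\|_{L^2(I\times\R^3)}\lesssim T^{-1/3}.
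\end{equation}

We recall three tools from \cite{W2,W3}, with their short proofs. Indices $1,2$
refer to two particles, and $z=w_1-w_2$. First, $\dot w=E-w/t$ along
characteristics, and differentiation shows that $H=\frac12|w|^2+U$ satisfies
\begin{equation}\label{H}
\frac d{dt}(tH_1)=-\frac12|w_1|^2
+t\int\frac{(x_1-x_2)\cdot w_2}{4\pi|x_1-x_2|^3}\,f_2 .
\end{equation}

Second, let $B\ge0$ be a $C^1$ function on an interval $I'\subset I$, and let
$\Var$ denote the total variation after extension by zero outside $I'$. For two
characteristics and any $\lambda>0$,
\begin{equation}\label{pass}
\frac1\lambda\int_{I'}B|z|^2\,1_{|x_1-x_2|\le\lambda}\,dt\le C\Var(Bz).
\end{equation}
Indeed, $y=(x_1-x_2)/t$ satisfies $\dot y=z/t$. The convex function
$\Psi(y)=(|y|^2+\lambda^2/T^2)^{1/2}$ has $|\nabla\Psi|\le1$, and
$D^2\Psi\ge cT/\lambda$ for $|y|\le\lambda/T$. It suffices to integrate
$Bz\cdot\frac d{dt}\nabla\Psi(y)$ by parts.

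Third, put
\[
J_k=\sup_IM_k+\int_I\int|E|\,m_{k-1},\qquad n=\|m_2\|_{L^2(I\times\R^3)} .
\]
In the variables $(\log t,\xi,w)$ the phase space density is $g=t^3f$. The
tensor $1_I\int(1,w)\otimes(1,w)\,|w|^3g\,dw$ has $D_0\lesssim J_3$ and
$D_1\lesssim J_4$. Apply (\ref{CI2}) and (\ref{det}) with $\omega=|w|^3$. On
returning to $(t,x)$ a factor $T^2$ appears on both sides, and so
\begin{equation}\label{n}
n^2\lesssim J_3^{1/3}J_4 .
\end{equation}

We also use the bound $|v|\lesssim t^{2/3}$ on the support of $f$, proved in
\cite{R}. It gives $|w|\lesssim T$ and $\rho\lesssim T^3$ on $I$. In the
integrals below with kernel $|x_1-x_2|^{-2}$ the numerator is $O(T^5)$, so
distances outside $[T^{-20},T^{20}]$ contribute $O(T^{-2})$. The other distances
form $O(\log T)$ dyadic ranges $\lambda/2<|x_1-x_2|\le\lambda$.

\begin{lemma}\label{moment}
We have $M_6(t)\lesssim t^{-1.52}$, $M_5(t)\lesssim t^{-1.39}$ and
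$J_5\lesssim T^{-1.145}$.
\end{lemma}

\prf Fix an integer $N$, and let $\Lambda\ge1$ be the least number such that
$\iint H^3f\le\Lambda^4t^{-1.52}$ on $[1,2^N]$. Let $I\subset[2,2^N]$ and
$q=\Lambda T^{-0.13}$. By interpolation, $M_k\lesssim q^{k-2}/T$ on $I$ for
$2\le k\le6$.

We have $\|E\|_6\lesssim\|\rho\|_2$ and
$\|m_{k-1}\|_{6/5}\le\|m_2\|_2^{1/3}M_{(3k-5)/2}^{2/3}$. With (\ref{input}) and
H\"older's inequality in time, these give
\[
J_k\lesssim q^{k-3}\bigl(qT^{-1}+T^{-2/3}n^{1/3}\bigr),\qquad k=3,4,5 .
\]
Inserting this in (\ref{n}), we find
$n\lesssim q^{7/6}T^{-2/3}+q^{9/14}T^{-4/7}$. Hence
\begin{equation}\label{Jk}
n\lesssim\Lambda^{7/6}T^{-0.655},\qquad
J_k\lesssim\Lambda q^{k-3}T^{-0.885}\quad(k=3,4,5).
\end{equation}
Moreover
$\int|E|m_1\le\|E\|_2^{1/4}\|E\|_6^{3/4}\|\rho\|_2^{1/2}M_2^{1/2}
\lesssim T^{-5/8}\|\rho\|_2^{5/4}$, so that $J_2\lesssim T^{-2/3}$.

By (\ref{H}),
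\[
\frac d{dt}\Bigl(t^3\iint H^3f\Bigr)\le3t^3\,\Theta(t),\qquad
\Theta=\iint H_1^2\,\frac{(x_1-x_2)\cdot w_2}{4\pi|x_1-x_2|^3}\,f_1f_2 .
\]
Write $H_1^2=\frac14|w_1|^4+O(T^{-1/2}|w_1|^2+T^{-1})$. For the error terms we
use the Hardy-Littlewood-Sobolev inequality and
\[
\|m_1\|_2^2\le\|\rho\|_2\|m_2\|_2,\quad
\|m_2\|_{6/5}\le M_2^{2/3}\|m_2\|_2^{1/3},\quad
\|m_1\|_{6/5}^2\le M_2\|\rho\|_{3/2}.
\]
Their contribution to $\int_I|\Theta|$ is at most a constant times
\[
\int_I\Bigl(\frac{\|m_1\|_2\|m_2\|_{6/5}}{T^{1/2}}
+\frac{\|\rho\|_2\|m_1\|_{6/5}}T\Bigr)
\lesssim\frac{n^{5/6}}T+T^{-19/12}\lesssim\Lambda T^{-1.52}.
\]
In the main term we exchange the two particles and use
\[
\bigl||w_1|^4w_2-|w_2|^4w_1\bigr|\le5|z|\bigl(|w_1|^3|w_2|+|w_2|^3|w_1|\bigr).
\]
Let $B=|w_1|^4|w_2|^2$. With suprema of the $M_k$ over $I$ understood,
\[
\iint\Var(Bz)f_1f_2\lesssim J_5M_2+J_4M_3+J_3M_4+J_2M_5
\lesssim\Lambda^3T^{-1.39-2/3}.
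\]
The Cauchy-Schwarz inequality, (\ref{pass}) and Young's inequality give, for
every $\lambda$,
\begin{align*}
\lambda^{-2}\int_I\iint_{|x_1-x_2|\le\lambda}|z||w_1|^3|w_2|\,f_1f_2
&\lesssim\bigl(\Lambda^3T^{-1.39-2/3}\bigr)^{1/2}\bigl(nT^{-1/3}\bigr)^{1/2}\\
&\lesssim\Lambda^3T^{-1.5225}.
\end{align*}
Summing over the dyadic ranges yields $\int_I|\Theta|\lesssim\Lambda^3T^{-1.52}$.
Summing over dyadic $T$ then yields $\iint H^3f\lesssim\Lambda^3t^{-1.52}$ on
$[1,2^N]$. Thus $\Lambda^4\lesssim\Lambda^3$, and $\Lambda$ is bounded
independently of $N$. The lemma follows from $M_k\lesssim q^{k-2}/T$ and
(\ref{Jk}). \prfe

\begin{thm}\label{point}
Every solution of (VP) satisfies, for $t\ge1$,
\[
\|\partial_xU(t)\|_\infty\lesssim t^{-1/2},\qquad
\sup_{{\rm supp}f(t)}\Bigl|v-\frac xt\Bigr|\lesssim t^{-1/36},\qquad
\|\rho(t)\|_\infty\lesssim t^{-1/12}.
\]
Every characteristic in the support has a limit velocity, and
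$|V(t)-V_\infty|\lesssim t^{-1/36}$ uniformly.
\end{thm}

\prf The field of a density $\mu$ is bounded by
$C\|\mu\|_\infty^{2/3}\|\mu\|_1^{1/3}$. So the particles with $|w|$ in a given
dyadic range create a field $\lesssim M_6^{1/3}$, and those with $|w|\le1/t$ a
field $\lesssim t^{-2}$. Hence
$\|E\|_\infty\lesssim t^{-1.52/3}\log(1+t)\lesssim t^{-1/2}$.

It remains to bound $t^{1/18}H$ on the support. The other assertions then
follow from $f\le\|f\|_\infty$ and $\frac d{dt}(X/t)=w/t$. Suppose that the
maximum of $t^{1/18}H$, over the support and over $1\le t\le2T$, is attained by
particle $1$ at time $2T$, and put $Q^2=H_1(2T)$. It is enough to show that
$Q\lesssim T^{-1/36}$ in this situation. We may assume that $T$ is large and
$Q\ge T^{-1/36}$. On $I$ we then have $U\le Q^2/4$, and $|w|\le2Q$ for all
particles.

Let $I'=[t_0,2T]$ be the largest such subinterval of $I$ on which
$H_1\ge Q^2/2$. There $|w_1|\ge Q/2$. Either $H_1(t_0)=Q^2/2$, or $t_0=T$ and
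$H_1(t_0)\le2^{1/18}Q^2$. In both cases $tH_1$ increases by at least $TQ^2/2$
over $I'$. With $b=T^{-0.278}$, (\ref{H}) therefore gives
\[
Q^2\lesssim Y:=\int_{I'}\int\frac{b+|w_2|}{|x_1-x_2|^2}\,f_2,
\qquad\text{while}\qquad\int_{I'}|E(t,x_1)|\,dt\le\frac Yb .
\]
Let $B=b^5+|w_2|^5$. By Lemma \ref{moment}, $\int Bf_2\lesssim b^5=T^{-1.39}$.
By (\ref{input}), $\int_I\int|E|\rho\lesssim T^{-1/3}\le Q$. Hence
\[
\int\Var(Bz)f_2\lesssim b^4Y+Q(b^5+J_5)\lesssim T^{-1.112}Y+QT^{-1.145}.
\]
Since $f$ is bounded and $|w_1|\ge Q/2$, we also have, for every $\lambda$,
\[
\frac1{\lambda^3}\int_{I'}\int_{|x_1-x_2|\le\lambda}
\frac{(b+|w_2|)^2}{B|z|^2}f_2
\lesssim\int_{I'}\int\frac{dw_2\,dt}{(b+|w_2|)^3|w_1-w_2|^2}
\lesssim\frac{T\log T}{Q^2}.
\]
Apply the Cauchy-Schwarz inequality and (\ref{pass}) in each dyadic range. The
remainder $O(T^{-2})$ is negligible because $Y\gtrsim Q^2$, and we obtain
\[
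Q^2Y^2\lesssim\bigl(T^{-0.112}Y+QT^{-0.145}\bigr)\log^3T .
\]
As $Y\gtrsim Q^2$, either $Q^4\lesssim T^{-0.112}\log^3T$ or
$Q^5\lesssim T^{-0.145}\log^3T$. Both $0.112/4$ and $0.145/5$ exceed $1/36$, so
$Q\lesssim T^{-1/36}$. \prfe

\begin{thebibliography}{99}
\bibitem{AF} E.~Acerbi, N.~Fusco, Semicontinuity problems in the calculus of
variations, Arch. Rational Mech. Anal. 86 (1984).
\bibitem{BD} C.~Bardos, P.~Degond, Global existence for the Vlasov-Poisson
equation in 3 space variables with small initial data, Ann. Inst. H.~Poincar\'e
Anal. Non Lin\'eaire 2 (1985).
\bibitem{B} Y.~Brenier, Convergence of the Vlasov-Poisson system to the
incompressible Euler equations, Comm. Partial Differential Equations 25 (2000).
\bibitem{DR} J.~Dolbeault, G.~Rein, Time-dependent rescalings and Lyapunov
functionals for the Vlasov-Poisson and Euler-Poisson systems, and for related
models of kinetic equations, fluid dynamics and quantum physics, Math. Models
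Methods Appl. Sci. 11 (2001); arXiv:math/9910041.
\bibitem{H} E.~Horst, Symmetric plasmas and their decay, Comm. Math. Phys. 126
(1990).
\bibitem{IR} R.~Illner, G.~Rein, Time decay of the solutions of the
Vlasov-Poisson system in the plasma physical case, Math. Methods Appl. Sci. 19
(1996).
\bibitem{IPWW} A.~Ionescu, B.~Pausader, X.~Wang, K.~Widmayer, On the asymptotic
behavior of solutions to the Vlasov-Poisson system, arXiv:2005.03617.
\bibitem{Ka} E.~Katriadakis, Global well-posedness for the four-dimensional
repulsive Vlasov-Poisson system and for Vlasov-Riesz equations,
arXiv:2609.09512.
\bibitem{LP} P.-L.~Lions, B.~Perthame, Propagation of moments and regularity for
the 3-dimensional Vlasov-Poisson system, Invent. Math. 105 (1991).
\bibitem{Pa} S.~Pankavich, Exact large time behavior of spherically symmetric
plasmas, SIAM J. Math. Anal. 53 (2021).
\bibitem{P} B.~Perthame, Time decay, propagation of low moments and dispersive
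effects for kinetic equations, Comm. Partial Differential Equations 21 (1996).
\bibitem{Pf} K.~Pfaffelmoser, Global classical solutions of the Vlasov-Poisson
system in three dimensions for general initial data, J. Differential Equations
95 (1992).
\bibitem{R} G.~Rein, Growth estimates for the solutions of the Vlasov-Poisson
system in the plasma physics case, Math. Nachr. 191 (1998).
\bibitem{Sc} J.~Schaeffer, Global existence of smooth solutions to the
Vlasov-Poisson system in three dimensions, Comm. Partial Differential Equations
16 (1991).
\bibitem{S1} D.~Serre, Divergence-free positive symmetric tensors and fluid
dynamics, Ann. Inst. H.~Poincar\'e Anal. Non Lin\'eaire 35 (2018).
\bibitem{S2} D.~Serre, Compensated integrability. Applications to the
Vlasov-Poisson equation and other models of mathematical physics, J. Math. Pures
Appl. 127 (2019); arXiv:1803.02641.
\bibitem{W1} Z.~Wang, A critical density estimate for the Vlasov-Poisson system:
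energy conservation and moment propagation, arXiv:2607.26840.
\bibitem{W2} Z.~Wang, A Coulomb-corrected labeled energy and growth estimates
for the Vlasov-Poisson system, arXiv:2607.26847.
\bibitem{W3} Z.~Wang, Uniform velocity support for the repulsive Vlasov-Poisson
system, arXiv:2611.30914.
\bibitem{Y} D.~Yang, Growth estimates and uniform decay for the Vlasov-Poisson
system, Math. Methods Appl. Sci. 40 (2017).
\end{thebibliography}

\end{document}
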